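# Large values and the non-spherical sup-norm problem for $\mathrm{SL}_2(\mathbb C)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hecke–Maaß cusp forms on $\mathrm{SL}_2(\mathbb Z[i])\backslash\mathrm{SL}_2(\mathbb C)$ whose minimal $K$-type has large dimension $2\ell+1$. On compact sets, we bound the vector-valued form by $\ell^{5/6+\varepsilon}$ and each of its Wigner components by $\ell^{2/3+\varepsilon}$. The previous exponents, due to Blomer, Harcos, Maga and Milićević, were $4/3$ and $26/27$. The main tools are a large values estimate for the highest weight vector and a count of matrices of square determinant close to $K$.

## 1. Introduction

### 1.1. The non-spherical sup-norm problem

Since the work of Iwaniec and Sarnak [IS], pointwise bounds for arithmetic eigenfunctions have mostly been studied in terms of the eigenvalue or the level. Blomer, Harcos, Maga and Milićević [BHMM1] introduced the dimension of the $K$-type as a third parameter. We work in their setting.

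Let $\mathcal O=\mathbb Z[i]$, $G=\mathrm{SL}_2(\mathbb C)$, $K=\mathrm{SU}_2(\mathbb C)$ and $\Gamma=\mathrm{SL}_2(\mathcal O)$. Fix compact sets $I\subset i\mathbb R$ and $\Omega\subset G$. Throughout, $V\subset L^2(\Gamma\backslash G)$ is a cuspidal automorphic representation, so the Hecke operators act on it by scalars. Its spectral parameter $\nu_V$ lies in $I$, and its minimal $K$-type $\tau_\ell$ has dimension $2\ell+1$ for an integer $\ell\ge1$.

The Wigner basis $\{\phi_q:|q|\le\ell\}$ of this $K$-type is orthonormal, and $\operatorname{diag}(e^{i\varrho},e^{-i\varrho})$ acts on $\phi_q$ by $e^{2qi\varrho}$. Put $\Phi=(\sum_q|\phi_q|^2)^{1/2}$. By [BHMM1, Th. 1–3], we have on $\Omega$
$$\Phi\ll\ell^{4/3+\varepsilon},\qquad \phi_q\ll\ell^{26/27+\varepsilon},\qquad \phi_0\ll\ell^{7/8+\varepsilon},\qquad \phi_{\pm\ell}\ll\ell^{1/2+\varepsilon},\tag{1.1}$$
where the last bound assumes that $V$ lifts to $\mathrm{PGL}_2$. Power savings for $\mathrm{GL}_n(\mathbb R)$ were recently obtained in [BHMM2], but we know of no improvement of (1.1) in the literature.

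### 1.2. Main results I: vector-valued forms

**Theorem 1.** *For any $\varepsilon>0$ we have*
$$\|\Phi|_\Omega\|_\infty\ll_{\varepsilon,I,\Omega}\ell^{5/6+\varepsilon}.$$

The baseline exponent in [BHMM1] is $3/2$, while $\|\Phi\|_2=(2\ell+1)^{1/2}$ suggests that the true exponent on compact sets is $1/2$. We do not reach $1/2$. Theorem 1 covers two thirds of the distance between these exponents, where (1.1) covers one sixth.

### 1.3. Main results II: individual vectors

**Theorem 2.** *Let $|q|\le\ell$ and $Q=1+\ell-|q|$. For any $\varepsilon>0$ we have*
$$\|\phi_q|_\Omega\|_\infty\ll_{\varepsilon,I,\Omega}\ell^{\varepsilon}\bigl(\ell^{1/2}Q^{1/8}+\ell^{5/12}Q^{1/4}\bigr)\ll\ell^{2/3+\varepsilon}.$$

This improves the second and third bounds in (1.1), and it gives the fourth without the lifting hypothesis.

### 1.4. Large values of the highest weight vector

We deduce both theorems from properties of the single function $f:=\phi_\ell$. Its modulus is right invariant under the diagonal subgroup $M\subset K$, and Schur orthogonality gives
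$$\Phi(g)^2=(2\ell+1)\int_K|f(gk)|^2\,dk.\tag{1.2}$$
The question is therefore how often $|f|$ can be large on the two-sphere $gK/M$.

**Theorem 3.** *Let $g\in\Omega$, and let $k_1,\dots,k_R\in K$ have $\ell^{-1/2}$-separated images in $K/M$. For any $\varepsilon>0$ we have*
$$\sum_{j\le R}|f(gk_j)|^4\ll_{\varepsilon,I,\Omega}\ell^\varepsilon\bigl(\ell^2+R\,\ell^{5/3}\bigr).$$

**Remark 1.** If $V$ lifts to $\mathrm{PGL}_2$, inserting the last bound of (1.1) into (1.2) and (5.1) already gives the exponents $1$ for $\Phi$ and $3/4$ for $\phi_q$. Most of our work goes into passing these values. If the term $R\ell^{5/3}$ could be removed, the exponents would drop to $3/4$ and $5/8$.

To prove Theorem 3, we write $f(x)^2$ as a Shimizu lift [Sh]. On the diagonal, the theta kernel splits into a unary and a ternary factor. The inner products of the ternary factors are central values of an Epstein zeta function, which we estimate by Weyl differencing.

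The splitting, followed by an inner product formula of Rallis type, is taken from Nelson's work on quantum variance [Ne]. Theta kernels were applied to sup-norms by Steiner and Khayutin–Steiner (see [KS]). Squaring a form and then invoking a Weyl bound has a precedent in the $L^4$-bound of Blomer, Khan and Young [BKY].

### 1.5. Matrix counting

Theorem 3 controls the contribution to (1.2) of sets of measure at most $\ell^{-1/6}$. For larger sets we use the amplifier of [IS], applied to $|f|$ in the spirit of Bourgain and Lindenstrauss [BL]. This leads to counting Hecke points in an arbitrary union of thin tubes through a point. We treat this count with the spherical spectrum, as is done for a different count in the proof of [BHMM2, Th. 2].

The arithmetic input is Lemma 7. It counts matrices of square determinant within distance $h$ of $K$ with the cubic dependence on $h$ predicted by volume. The corresponding bounds of [BHM], quoted in [BHMM1, §8], are linear in $h$.

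### 1.6. Notation

Implied constants may depend on $\varepsilon,I,\Omega$, and $A\preccurlyeq B$ means $A\ll\ell^\varepsilon B$ for every $\varepsilon>0$. We fix an arbitrarily small $\eta>0$ and let $\preccurlyeq$ absorb factors $\ell^{O(\eta)}$ as well. We assume that $\Omega=\Omega K$ and that $\ell$ is large, since bounded $\ell$ is covered by Sobolev's inequality. We put
$$\delta=\ell^{-1/2},\quad\psi(z)=e^{2\pi i\Re z},\quad\chi(z)=(z/|z|)^{2\ell},\quad a_r=\begin{pmatrix}r&\\&r^{-1}\end{pmatrix},\quad n_z=\begin{pmatrix}1&z\\&1\end{pmatrix}.$$
The entries of a matrix $X$ are $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, its adjugate is $X^\iota$, and its Frobenius norm is $\|X\|$. The entries of $X'$ are primed.

## 2. Preliminaries

### 2.1. The highest weight vector

With $\nu=\pm\nu_V$, we model $V$ by the functions on $\mathbb C^2\setminus\{0\}$ satisfying $U(tz)=\chi(t)|t|^{2\nu-2}U(z)$. The action $\pi$ is right translation of row vectors, and the norm is that of $L^2(S^3)$ with the probability measure. We may assume that $\phi_q$ corresponds to
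$$e_q(z)=(2\ell+1)^{1/2}\binom{2\ell}{\ell+q}^{1/2}z_1^{\ell+q}z_2^{\ell-q}\|z\|^{2\nu-2-2\ell}.\tag{2.1}$$

**Lemma 1.** *There is a real $\sigma\in C_c^\infty(-1,1)$ with $\sigma^{(j)}\ll_j\ell^{(j+1)\eta}$ and the following property. Let $D$ be one of $\operatorname{diag}(1,-1)$, $\delta E_{12}$, $i\delta E_{12}$, $\delta E_{21}$, $i\delta E_{21}$, and let $u\in\{f,f^2\}$. Then, uniformly for $x$ in any fixed compact set,*
$$u(x)=\int\sigma(t)\,u(x\exp tD)\,dt+O(\ell^{-10}).$$

*Proof.* Differentiating (2.1) gives, on $S^3$,
$$D^je_\ell(z)\ll_j\sqrt\ell\,|z_1|^{2\ell-j}(1+\ell|z_2|^2)^j.$$
As $|z_2|^2$ is uniformly distributed on $[0,1]$, we get $\|D^jf\|_2\ll_j1$. The vector $D^jf$ involves only the $K$-types $\tau_{\ell'}$ with $\ell'\le\ell+j$, on which the elliptic Laplacian of $G$ has eigenvalues $O_j(\ell^2)$. Sobolev's inequality gives $D^jf\ll_j\ell^4$ on compact sets.

Take $\sigma(t)=\ell^\eta\sigma_0(\ell^\eta t)$, where $\sigma_0\in C_c^\infty(-1,1)$ has integral $1$ and vanishing moments of orders $1,\dots,\lceil20/\eta\rceil$. The claim follows from Taylor's theorem. ∎

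Applying the lemma in all five directions and averaging over $M$, we obtain for $x\in\Omega$
$$|f(x)|\preccurlyeq\delta^{-4}\int_{\mathcal U}|f(xy)|\,dy+\ell^{-9},\qquad \mathcal U=\{y\in G:\|y\|\le10,\ |y_{12}|,|y_{21}|\le10\delta\}.\tag{2.2}$$

### 2.2. Hecke operators and Fourier expansion

Let $\Gamma_n\subset\mathrm M_2(\mathcal O)$ consist of the matrices of determinant $n\ne0$, and put $\tilde\gamma=\gamma/\sqrt{\det\gamma}$. The operators $T_n\phi(x)=|n|^{-1}\sum_{\gamma\in\Gamma\backslash\Gamma_n}\phi(\tilde\gamma x)$ are self-adjoint and satisfy
$$T_mT_n=\sum_{(d)\mid(m,n)}T_{mn/d^2}.\tag{2.3}$$
Let $\lambda(n)$ be the eigenvalues on $V$. A smooth $\phi\in V$ has the expansion
$$\phi(x)=\sum_{n\ne0}\frac{\lambda(n)}{|n|}W_\phi(a_{\sqrt n}x),\qquad W_\phi(x)=\int_{\mathbb C/\mathcal O}\phi(n_zx)\psi(-z)\,dz.$$

We use two standard facts of Rankin–Selberg theory. First (see [MV, §2.2] and [Ma, Prop. 3.2]),
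$$\|\phi\|_2^2\asymp L(1,\operatorname{ad}V)\int_{\mathbb C^\times}|W_\phi(a_r)|^2\,d^\times r,\qquad L(1,\operatorname{ad}V)\gg\ell^{-\varepsilon}.\tag{2.4}$$
Second, the eigenvalues of any cuspidal representation in $L^2(\Gamma\backslash G)$ with analytic conductor $\mathcal C$ satisfy Iwaniec's bound
$$\sum_{0<|n|^2\le x}\lambda(n)^2\ll\mathcal C^\varepsilon x.\tag{2.5}$$
For $x\le\mathcal C^{O(1)}$ this follows from [Li], and for larger $x$ from the Rankin–Selberg asymptotic.

These facts hold for $\mathrm{GL}_2$ with any unitary central character. They therefore apply also when $\lambda(i)=-1$, because then $x\mapsto(\det x/|\det x|)^2\phi(\tilde x)$ is a cusp form for $\mathrm{GL}_2(\mathcal O)$.

Let $\mathcal F$ be a fundamental domain for $\Gamma\backslash G$ consisting of points $w=n_za_rk$ with $z\ll1$ and $r\ge1/2$. Put $\mathcal W(r)=\int_K|W_\phi(a_rk)|^2dk$. As $dw\asymp r^{-5}dz\,dr\,dk$, Parseval's identity gives
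$$\int_{\mathcal F}r^2|\phi(w)|^2dw\ll\int_0^\infty\frac{\mathcal W(r)}{r^2}\sum_{0<|n|\le4r^2}\frac{\lambda(n)^2}{|n|}\,\frac{dr}r\preccurlyeq\|\phi\|_2^2.\tag{2.6}$$
The last step uses (2.5), and (2.4) for the vectors $\pi(k)\phi$.

### 2.3. The Weil representation

For a non-degenerate complex quadratic space $(E,\mathsf q)$, the Weil representation $\omega$ of $G$ on the Schwartz space of $E$ commutes with $\mathrm O(E)$ and satisfies
$$\omega(n_za_r)F(X)=\psi(z\,\mathsf q(X))\,r^{\dim E}F(rX),\qquad r>0.\tag{2.7}$$
No metaplectic cover is needed over $\mathbb C$. Orthogonal sums correspond to tensor products, and $-\mathsf q$ gives the complex conjugate representation. For the form $u\cdot v$ on $\mathbb C^n\times\mathbb C^n$, put $F^\sharp(u,u')=\int F(u,v)\psi(v\cdot u')\,dv$. Viewing $U=(u,u')$ as an $n\times2$ matrix, we have
$$(\omega(w)F)^\sharp(U)=F^\sharp(Uw).\tag{2.8}$$
See [We] for these facts.

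### 2.4. Lattice points in boxes

For $x,y\in\Omega$, the lattice $\Lambda=\Lambda(x,y)=x^{-1}\mathrm M_2(\mathcal O)y$ has covolume $1$, and its nonzero elements have norm $\gg1$. It is self-dual for the pairing $\psi(ad'+da'-bc'-cb')$.

A *box* $\mathcal B$ is a product of four discs centered at $0$ in the coordinates $a,b,c,d$. If its radii are $(r_a,r_b,r_c,r_d)$, the dual box $\mathcal B^\circ$ has radii $(r_d^{-1},r_c^{-1},r_b^{-1},r_a^{-1})$. Write $[\mathcal B]=\#(\Lambda\cap\mathcal B)$.

By covering, multiplying one radius by $t\ge1$ multiplies $[\mathcal B]$ by $O(t^2)$. We use this freely. Moreover,
$$[\mathcal B][\mathcal B']\ll[\mathcal B+\mathcal B'][\mathcal B\cap\mathcal B'],\qquad[\mathcal B]\asymp\operatorname{vol}(\mathcal B)[\mathcal B^\circ].\tag{2.9}$$
The first bound comes from the fibers of the addition map. The second is Poisson summation for $1_{\mathcal B}*1_{\mathcal B}$ and for $1_{\mathcal B^\circ}*1_{\mathcal B^\circ}$.

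Finally, $\mathcal N_Y(x,y)$ denotes $[\mathcal B]$ for the radii $(Y,Y\delta,Y\delta,Y)$.

## 3. Theta kernels and an Epstein zeta function

### 3.1. A symmetric theta kernel

On the quadratic space $(\mathrm M_2(\mathbb C),\det)$, let
$$F(X)=c^{2\ell}e^{-\pi\|X\|^2},\qquad\Theta(w,x,y)=\sum_{\gamma\in\mathrm M_2(\mathcal O)}(\omega(w)F)(x^{-1}\gamma y).$$

**Lemma 2.** *There is a constant $C_V$ with $|C_V|^2\gg\ell^{-3-\varepsilon}\pi^{-2\ell}\ell!^2$ such that*
$$\int_{\Gamma\backslash G}\Theta(w,x,y)\phi_{-\ell}(w)\,dw=C_Vf(x)f(y).$$

*Proof.* We first show that $\Theta$ is symmetric in its three variables. The isometry $\iota$ fixes $F$, so $x$ and $y$ may be interchanged.

Here $\sharp$ is the Fourier transform in the second column, with kernel $\psi(bd'-db')$. It is an involution, it fixes $F$, it commutes with the left translations $L_x$, and it preserves the sum $\Sigma$ over $\mathrm M_2(\mathcal O)$. By (2.8), $\omega(w)=\sharp R_w\sharp$, where $R_w$ is right translation. Hence
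$$\Theta(w,x,y)=\Sigma(L_xR_y\sharp R_wF)=\Sigma(L_x\,\omega(y)R_wF)=\Theta(y,x,w).$$

Now we integrate against $\phi_{-\ell}(y)$. The singular $\gamma$ contribute nothing, by cuspidality. Unfolding the others gives
$$\int_{\Gamma\backslash G}\Theta(w,x,y)\phi_{-\ell}(y)\,dy=\sum_{n\ne0}|n|\lambda(n)\int_G(\omega(w)F)(\sqrt n\,y)\,\phi_{-\ell}(xy)\,dy.\tag{3.1}$$
Under left translation by $K$, the function $F$ is a highest weight vector of type $\tau_\ell$. So each integral on the right, as a function of $x$, is a multiple of $f$. By symmetry in $w$ and $x$, (3.1) equals $C_Vf(w)f(x)$ for some $C_V$. The stated identity follows by permuting the variables.

By (2.7), the term $n=1$ in (3.1) is $C_VW_f(w)f(x)$. Evaluating the corresponding vector in the model (2.1) at $(1,0)$, we get for $r>0$
$$C_VW_f(a_r)=r^4\int_G(rc)^{2\ell}e^{-\pi r^2\|X\|^2}\,b^{2\ell}(|a|^2+|b|^2)^{\nu-1-\ell}\,dX.$$
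Write $X=\left(\begin{smallmatrix}t&0\\u&1/t\end{smallmatrix}\right)k$ with $k=\left(\begin{smallmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{smallmatrix}\right)$. Then $b=t\beta$ and $c=u\alpha-\bar\beta/t$, and $dX$ is a constant multiple of $t\,dt\,du\,dk$. The Gaussian $u$-integral replaces $c^{2\ell}$ by $r^{-2}(\bar\beta/t)^{2\ell}$, and $\int_K|\beta|^{4\ell}dk=(2\ell+1)^{-1}$. Up to an absolute constant, we are left with
$$(2\ell+1)^{-1}r^{2\ell+2}K_{\ell-\nu}(2\pi r^2).$$
The lower bound for $C_V$ now follows from (2.4) and the classical integral
$$\int_0^\infty y^{2\ell+2}|K_{\ell-\nu}(2\pi y)|^2\frac{dy}y=\frac{|\Gamma(\ell+1+\nu)|^2}{8(2\ell+1)\pi^{2\ell+2}}.\qquad∎$$

Write $X=\frac t2\,\mathrm{id}+X_0$ with $X_0$ traceless. Then $F(X)=e^{-\pi|t|^2/2}F_0(X_0)$, where $F_0$ is the restriction of $F$. Accordingly
$$\Theta(w,x,x)=\sum_{\mu\in\mathcal O/2\mathcal O}\theta_\mu(w)h_\mu(w,x),\qquad h_\mu(w,x)=\sum_{\gamma_0}(\omega(w)F_0)(x^{-1}\gamma_0x).\tag{3.2}$$
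Here $\gamma_0=\left(\begin{smallmatrix}s/2&b\\c&-s/2\end{smallmatrix}\right)$ with $b,c,s\in\mathcal O$ and $s\equiv\mu\pmod2$. The function $\theta_\mu(w)$ is the sum of $\omega(w)e^{-\pi|t|^2/2}$ over $t\equiv\mu\pmod 2$.

By (2.8), $\omega(K)$ fixes $e^{-\pi\|X\|^2}$. Since $K$ has no nontrivial characters, it also fixes the tensor factor $e^{-\pi|t|^2/2}$. Thus (2.7) gives
$$\theta_\mu(n_za_rk)\ll r,\qquad r\ge1/2.\tag{3.3}$$

### 3.2. An inner product formula

Let
$$\Psi(X)=(\bar ad)^{2\ell}e^{-\pi\|X\|^2},\qquad\mathcal E(x,y)=\int_0^\infty\sum_{\gamma\in\mathrm M_2(\mathcal O)}\Psi(rx^{-1}\gamma y)\,r^3dr.$$
The next lemma is an explicit case of the Siegel–Weil formula for $\mathrm{SL}_2\times\mathrm O_6$. We prove it directly, as we need its dependence on $\ell$.

**Lemma 3.** *There is an absolute constant $c_0>0$ such that*
$$\int_{\mathcal F}\sum_\mu h_\mu(w,x)\overline{h_\mu(w,y)}\,dw=\frac{c_0}{2\ell+1}\,\mathcal E(x,y).$$

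*Proof. Step 1.* Identify $\mathrm M_2(\mathbb C)$ with $\mathbb C^4$, and let $p_{ab}=ab'-ba'$, etc., be the coordinates of $X\wedge X'$. Map $X\wedge X'$ to the traceless parts of $XX'^\iota$ and $X'^\iota X$. These are
$$X_0=\begin{pmatrix}s/2&-p_{ab}\\p_{cd}&-s/2\end{pmatrix},\qquad X_0'=\begin{pmatrix}s'/2&p_{bd}\\-p_{ac}&-s'/2\end{pmatrix},$$
with $s=p_{ad}-p_{bc}$ and $s'=p_{ad}+p_{bc}$. This map is an isometry, and it identifies $\wedge^2\mathcal O^4$ with the lattice of pairs occurring in $\sum_\mu h_\mu\bar h_\mu$. The form $\det X_0-\det X_0'$ becomes the Pfaffian, and $F_0\otimes\overline{F_0}$ becomes
$$\mathbf F(p)=(p_{cd}\,\overline{p_{ac}})^{2\ell}e^{-\pi\|p\|^2}.$$
The map $X\mapsto x^{-1}Xy$ induces $(X_0,X_0')\mapsto(x^{-1}X_0x,y^{-1}X_0'y)$. It therefore suffices to compare, for $m\in\mathrm{SL}_4(\mathbb C)$, the functions
$$\mathcal I(m)=\int_{\mathcal F}\sum_{p\in\wedge^2\mathcal O^4}(\omega(w)\mathbf F)(mp)\,dw,\qquad\mathcal E(m)=\int_0^\infty\sum_{v\in\mathcal O^4}\Psi(rmv)\,r^3dr.$$

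Under $\operatorname{diag}(e^{-i\varrho},1,1,e^{i\varrho})$, both $\mathbf F$ and $\Psi$ transform by the nontrivial character $e^{4i\ell\varrho}$. In particular $(\omega(w)\mathbf F)(0)=0$ and $\Psi(0)=\int\Psi=0$. By (2.7) and Poisson summation, both integrals converge rapidly, locally uniformly in $m$.

*Step 2.* Write $\mathbb C^4=\mathbb C\mathbf e\oplus\mathbb C^3$ with $\mathbf e$ the first basis vector, and put $X=m\mathbf e$. We claim that
$$\int_{\mathbb C^3}\mathbf F(m(\mathbf e\wedge u))\,du=\frac{(2\ell)!}{\pi^{2\ell}}\frac{(\bar ad)^{2\ell}}{\|X\|^{4\ell+4}}=\frac{2\pi^2}{2\ell+1}\int_0^\infty\Psi(rX)r^3dr.\tag{3.4}$$
The second equality is a gamma integral. The left side is $\|X\|^{-4}$ times the Euclidean integral of $\mathbf F$ over $X\wedge\mathbb C^4$, so for the first we may take $\|X\|=1$. It is then the mean of $(p_{cd}\overline{p_{ac}})^{2\ell}$ at $X\wedge X'$, where $X'$ has density $e^{-\pi\|X'\|^2}$. The mean of $p_{cd}\overline{p_{ac}}$ is $-\bar ad/\pi$, and Wick's formula gives (3.4).

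*Step 3.* For $\beta\in\mathbb C^3$, let $\mathbf n_\beta$ send $\mathbf e$ to $\mathbf e+\beta$ and fix $\mathbb C^3$. We compare the coefficients of $\psi(-\beta\cdot\xi)$ in $\mathcal I(m\mathbf n_\beta)$ and $\mathcal E(m\mathbf n_\beta)$ for $0\ne\xi\in\mathcal O^3$. Let $\varsigma(\xi)$ be the sum of $|t|^2$ over the elements $t\in\mathcal O$ dividing $\xi$.

Write $p=\mathbf e\wedge u+v$ with $v\in\wedge^2\mathbb C^3\cong\mathbb C^3$, so that the Pfaffian is $u\cdot v$. With $\mathbf F_m=\mathbf F\circ m$, we have
$$\mathbf F_{m\mathbf n_\beta}^\sharp(u,u')=\psi(-\beta\cdot(u\times u'))\,\mathbf F_m^\sharp(u,u').$$
By Poisson summation and (2.8), the integrand of $\mathcal I(m)$ is $\sum_U\mathbf F_m^\sharp(Uw)$, summed over integral $3\times2$ matrices. Those with $u\times u'=\xi$ form $\varsigma(\xi)/4$ free $\Gamma$-orbits, as they correspond to the $2\times2$ matrices whose determinant is a fixed greatest common divisor of $\xi$. The coefficient of $\mathcal I$ is therefore $\frac14\varsigma(\xi)O_1(\xi)$, where
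$$O_1(\xi)=\int_G\mathbf F_m^\sharp((u,u')w)\,dw\qquad(u\times u'=\xi).$$
Lebesgue measure on the rank two matrices is a constant multiple of $d\xi\,dw$, since $\mathrm{SL}_3(\mathbb C)$ acts transitively and preserves both. Hence $\int O_1(\xi)\psi(-\beta\cdot\xi)\,d\xi$ is an absolute constant times the left side of (3.4) at $m\mathbf n_\beta$.

In $\mathcal E(m\mathbf n_\beta)$, write $v=t\mathbf e+v'$. The terms with $t=0$ do not depend on $\beta$. For the others, apply Poisson summation in $v'$ and use $\Psi(tX)=\Psi(|t|X)$. The coefficient comes out as $\varsigma(\xi)O_2(\xi)$, where
$$O_2(\xi)=\int_0^\infty\int_{\mathbb C^3}\Psi(rm(\mathbf e+\beta))\psi(\beta\cdot\xi)\,d\beta\,r^3dr.$$
By Fourier inversion, $\int O_2(\xi)\psi(-\beta\cdot\xi)\,d\xi$ is the integral on the right of (3.4) at $m\mathbf n_\beta$. Both $O_1$ and $O_2$ are integrable, and continuous away from $0$. So (3.4) gives $O_1=4c_0O_2/(2\ell+1)$ with an absolute $c_0>0$.

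*Step 4.* By Step 3, $\mathcal I-c_0\mathcal E/(2\ell+1)$ is right invariant under all $\mathbf n_\beta$. It is also right invariant under $\mathrm{SL}_4(\mathcal O)$. These elements generate $\mathrm{SL}_4(\mathbb C)$, so the difference is constant. By Step 1 it transforms on the left by a nontrivial character, hence it vanishes. ∎

### 3.3. Reduction to exponential sums

Call a smooth function $\upsilon$ on $\mathbb C^4$ *admissible* if it is supported in $|z_1|,|z_4|\asymp1$, $|z_2|,|z_3|\le\ell^\eta$, and its derivatives of order $j$ are $O_j(\ell^{(j+2)\eta})$, with fixed implied constants. Put
$$S_N(x,y)=\sup_{\upsilon\text{ admissible}}\Bigl|\sum_{X\in\Lambda(x,y)}\chi(d/a)\,\upsilon\Bigl(\frac aN,\frac b{N\delta},\frac c{N\delta},\frac dN\Bigr)\Bigr|.\tag{3.5}$$

**Lemma 4.** *For $x_1,\dots,x_R\in\Omega$ with $R\ll\ell$, we have*
$$\sum_j|f(x_j)|^4\preccurlyeq1+\ell^2\max_j\sum_i\sum_NN^{-4}S_N(x_i,x_j),$$
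*where $N$ runs through the numbers $\sqrt\ell/2^n\gg1$ with $n\ge0$.*

*Proof.* Let $c_j=\overline{f(x_j)}^{\,2}$. In $\sum c_jf(x_j)^2$, use Lemma 1 to replace $f(x_j)^2$ by $\int\sigma(t)f(x_ja_{e^t})^2dt$. Insert Lemma 2 and (3.2), and apply Cauchy–Schwarz in $(\mu,w)$. By (3.3) and (2.6), the factor $\theta_\mu\phi_{-\ell}$ has norm $\preccurlyeq1$. Lemma 3 then gives
$$\Bigl(\sum_j|c_j|^2\Bigr)^2\preccurlyeq\sum_{i,j}c_i\bar c_j\,\mathcal K(x_i,x_j)+\sum_j|c_j|^2,$$
with the Hermitian kernel
$$\mathcal K(x,y)=\frac{\ell^2\pi^{2\ell}}{\ell!^2}\iint\sigma(t)\sigma(t')\,\mathcal E(xa_{e^t},ya_{e^{t'}})\,dt\,dt'.$$
By Schur's test, it suffices to prove that $\mathcal K\ll\ell^2\sum_NN^{-4}S_N+\ell^{-1}$.

Split the $r$-integral in $\mathcal E$ smoothly into dyadic ranges $r\asymp\rho$, symmetrically under $r\mapsto1/r$. The function $\Psi$ is its own Fourier transform for the pairing of §2.4. By Poisson summation, $\rho$ and $1/\rho$ contribute equally, so we may assume $\rho\ge1$.

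Put $\varpi(s)=(\pi s^2)^\ell e^{-\pi s^2}/\ell!$, so that
$$\pi^{2\ell}\ell!^{-2}\,\Psi(X)=\chi(d/a)\varpi(|a|)\varpi(|d|)e^{-\pi(|b|^2+|c|^2)}.$$
Replace $(r,t,t')$ by the variables $s_1=re^{t'-t}|a|$, $s_2=re^{t-t'}|d|$ and $t+t'$, and integrate out the last one. The contribution of $\rho$ to $\mathcal K$ becomes
$$\ell^2\rho^4\iint\varpi(s_1)\varpi(s_2)\sum_{X\in\Lambda}\chi(d/a)\,\upsilon_0\Bigl(\frac{s_1}{\rho|a|},\rho b,\rho c,\frac{s_2}{\rho|d|}\Bigr)\frac{ds_1\,ds_2}{s_1s_2}.$$
Here $\upsilon_0$ is supported where its first and last arguments are $\asymp1$. Its derivatives of order $j$ are $O_j(\ell^{(j+2)\eta})$, with Gaussian decay in the middle arguments.

The measure $\varpi(s)\,ds/s$ has mass $1/(2\ell)$, and each of its fixed moments outside $[\sqrt\ell/4,\sqrt\ell]$ is exponentially small. With a negligible total error, we restrict $s_1,s_2$ to this interval and cut off smoothly at $|\rho b|,|\rho c|\le\ell^\eta$. The inner sum is then of the form (3.5) with $N=\sqrt\ell/\rho$, and it is empty unless $N\gg1$. Since $\rho^4=\ell^2N^{-4}$, the claim follows. ∎

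## 4. Proof of Theorem 3

### 4.1. Weyl differencing

The following bound requires no Diophantine condition on $x$ and $y$.

**Lemma 5.** *For $x,y\in\Omega$ and $1\ll N\le\sqrt\ell$, we have $S_N(x,y)^2\preccurlyeq\ell^{4/3}\mathcal N_N(x,y)$.*

*Proof.* Let $S=\sum_X\varphi(X)$ be a sum as in (3.5). Let $\mathcal B(A,D)$ be the box with radii $(A,N\delta,N\delta,D)$, and abbreviate $[A,D]=[\mathcal B(A,D)]$. Put $H=N\ell^{-1/3}$. Averaging over shifts by $\Lambda\cap\mathcal B(H,H)$ and applying Cauchy–Schwarz, we obtain
$$|S|^2\preccurlyeq\frac{[N,N]}{[H,H]}\sum_{X'\in\Lambda\cap2\mathcal B(H,H)}|S(X')|,\qquad S(X')=\sum_{X\in\Lambda}\varphi(X+X')\overline{\varphi(X)}.\tag{4.1}$$

Put $\lambda_1=1+\ell|a'|/N$ and $\lambda_2=1+\ell|d'|/N$, so that $1\le\lambda_i\ll\ell^{2/3}$. The phase in $S(X')$ is
$$2\ell\,\Im\log(1+d'/d)-2\ell\,\Im\log(1+a'/a).$$
In the variable $a/N$, the second term has derivatives $O_j(\lambda_1)$. It is the imaginary part of a holomorphic function with second derivative $\asymp\ell|a'|/N$, so its Hessian determinant has size $\lambda_1^2$ when $\lambda_1\ge2$. The same holds for the first term, with $d/N$ and $\lambda_2$.

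By stationary phase, the Fourier transform of the summand is $\preccurlyeq\operatorname{vol}\mathcal B(N,N)/(\lambda_1\lambda_2)$. By integration by parts, the frequencies outside $\ell^{2\eta}\mathcal B(N/\lambda_1,N/\lambda_2)^\circ$ contribute negligibly. Poisson summation and (2.9) give
$$S(X')\preccurlyeq\lambda_1\lambda_2\,[N/\lambda_1,N/\lambda_2].$$

There are $\ll[N\lambda_1/\ell,N\lambda_2/\ell]$ shifts $X'$ with $\lambda_1,\lambda_2$ in given dyadic ranges. The intersection of the last two boxes has all radii at most $N\delta\le1$, so it contains $O(1)$ lattice points. The $a$- and $d$-radii of their sum are $\ll H\max(1,\ell^{1/3}/\lambda_i)$. By (2.9), these shifts contribute
$$\preccurlyeq[H,H]\prod_{i=1}^2\lambda_i\max(1,\ell^{1/3}/\lambda_i)^2\ll\ell^{4/3}[H,H]$$
to the sum in (4.1). ∎

### 4.2. Matrices with almost orthogonal columns

To control the pairs $(x,y)$ for which $\mathcal N_N(x,y)$ exceeds its expected size, we adapt the system of inequalities of Eskin, Margulis and Mozes [EMM, §5].

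**Lemma 6.** *Let $x,y\in\Omega$ and $Z,\Delta\ge1$. The number of $X\in\Lambda(x,y)$ with $\|X\|\asymp Z$ and $|a\bar b+c\bar d|\le\Delta$ is $\ll\Delta^8Z^{4+\varepsilon}$.*

*Proof.* The real-linear isometry $X\mapsto\left(\begin{smallmatrix}a&-\bar d\\c&\bar b\end{smallmatrix}\right)$ turns $a\bar b+c\bar d$ into the determinant. It maps $\Lambda(x,y)$ to a unimodular lattice $\Lambda_0$ in $\mathrm M_2(\mathbb C)\cong\mathbb R^8$ that ranges over a compact family. We let $G$ act by left multiplication.

For a unimodular lattice $\Lambda$, let $\alpha_i(\Lambda)$ be the maximum of $1/\operatorname{covol}(U\cap\Lambda)$ over the $\Lambda$-rational subspaces $U$ of real dimension $i$. A ball of radius $O(\Delta)$ contains $\ll\Delta^8\max_i\alpha_i(\Lambda)$ points of $\Lambda$.

If $\|X\|\asymp Z$ and $|\det X|\le\Delta$, then the smaller singular value of $X$ is $\ll\Delta/Z$. Hence $\|a_ZkX\|\ll\Delta$ on a set of $k\in K$ of measure $\gg Z^{-4}$. It thus suffices to prove that
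$$\int_K\max_i\alpha_i(a_Zk\Lambda_0)\,dk\ll Z^\varepsilon.\tag{4.2}$$

Let $s\ge1$, and let $\xi$ be a decomposable unit $i$-vector spanning $U$. For $1\le i\le4$,
$$\int_K\frac{dk}{\|a_sk\xi\|}=\int_U\int_Ke^{-\pi\|a_skX\|^2}dk\,dX\ll\int_U\min\Bigl(1,\frac1{s^2\|X\|^2}\Bigr)e^{-\|X\|^2/s^2}dX\ll1.$$
The same bound holds for $i>4$, because $\|a_sk\xi\|=\|a_{1/s}k\,\xi^\perp\|$, where $\xi^\perp$ is the Hodge dual.

Let $U$ attain $\alpha_i(\Lambda)$. The map $a_sk$ changes covolumes by a factor of at most $s^4$. If every other rational $i$-space has covolume at least $s^8$ times that of $U$, then $a_skU$ attains $\alpha_i(a_sk\Lambda)$ for all $k$. Otherwise, the inequality $\operatorname{covol}(U\cap U')\operatorname{covol}(U+U')\le\operatorname{covol}(U)\operatorname{covol}(U')$ gives $\alpha_i^2\le s^8\alpha_{i-j}\alpha_{i+j}$ for some $j\ge1$. In both cases,
$$\int_K\alpha_i(a_sk\Lambda)\,dk\ll\alpha_i(\Lambda)+s^8\max_{j\ge1}\bigl(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)\bigr)^{1/2}.$$
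Consequently $\alpha=\sum_{i=0}^8s^{-8i(8-i)}\alpha_i$ satisfies $\int_K\alpha(a_sk\Lambda)\,dk\ll\alpha(\Lambda)$ with an absolute constant.

Put $J(r)=\int_K\alpha(a_rk\Lambda_0)\,dk$ for $r\ge1$. If $|k_{11}|\ge1/2$, then $a_ska_r\in Ka_{r'}K$ with $r'\asymp rs$. It follows that $J(rs)\le CJ(r)$ with $C$ absolute. Choosing $s=C^{1/\varepsilon}$ and iterating proves (4.2). ∎

### 4.3. Completion of the proof

Let $x_i=gk_i$ be as in Theorem 3. We claim that
$$\sum_i\bigl(\mathcal N_Y(x_i,y)-1\bigr)\preccurlyeq Y^4,\qquad y\in\Omega,\quad1\le Y\le\ell^{1/4+\eta}.\tag{4.3}$$
Suppose that $0\ne X\in\Lambda(g,y)$ and that $k_i^{-1}X$ is counted. Then $\|X\|\asymp Z$ for some dyadic $1\le Z\ll Y$. The inner product of the columns of $X$ is at most $2Y^2\delta\le2\ell^{2\eta}$, so Lemma 6 allows $\preccurlyeq Z^4$ such $X$. One column of $X$ has norm $\gg Z$, and it confines $k_iM$ to a ball of radius $O(Y\delta/Z)$. This leaves $O(Y^2/Z^2)$ values of $i$, and (4.3) follows.

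If $N\le\ell^{1/4}$, we estimate trivially:
$$S_N(x,y)\preccurlyeq\mathcal N_{N\ell^\eta}(x,y)-1.$$

If $N>\ell^{1/4}$, put $Y=\sqrt\ell/N$ and $y^*=y\left(\begin{smallmatrix}&-1\\1&\end{smallmatrix}\right)$. The second part of (2.9) gives $\mathcal N_N(x,y)\asymp N^8\ell^{-2}\mathcal N_Y(x,y^*)$. We use Lemma 5 when $\mathcal N_Y(x,y^*)=1$, and the trivial bound $S_N\preccurlyeq\mathcal N_N$ otherwise. This yields
$$N^{-4}S_N(x,y)\preccurlyeq\ell^{-1/3}+Y^{-4}\bigl(\mathcal N_Y(x,y^*)-1\bigr).$$

In both ranges, (4.3) gives $\sum_iN^{-4}S_N(x_i,x_j)\preccurlyeq1+R\ell^{-1/3}$. Theorem 3 now follows from Lemma 4. ∎

## 5. Proof of Theorem 2

Choose $k\in K$ with first row $(\alpha,\beta)$ satisfying $|\alpha|^2=(\ell+q)/(2\ell)$. By (2.1) and Stirling's formula,
$$|\langle\pi(k)e_\ell,e_q\rangle|^2=\binom{2\ell}{\ell+q}|\alpha|^{2(\ell+q)}|\beta|^{2(\ell-q)}\asymp Q^{-1/2}.$$
The coefficient of $e^{2qi\varrho}$ in $f(ga_{e^{i\varrho}}k)$ is $\langle\pi(k)e_\ell,e_q\rangle\phi_q(g)$. Hölder's inequality gives
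$$|\phi_q(g)|^4\ll Q\int_0^\pi|f(ga_{e^{i\varrho}}k)|^4\,d\varrho.\tag{5.1}$$

The points $a_{e^{i\varrho}}kM$ traverse a circle at constant speed. Its length is $\asymp\delta\sqrt Q$, except that it is a single point when $Q=1$. Divide $[0,\pi]$ into $\lceil\sqrt Q\rceil$ equal intervals, and pick in each a point where the integrand is maximal. These points split into $O(1)$ sets that are $\delta$-separated. By Theorem 3,
$$|\phi_q(g)|^4\preccurlyeq Q^{1/2}\bigl(\ell^2+Q^{1/2}\ell^{5/3}\bigr).\qquad∎$$

## 6. Proof of Theorem 1

Fix $g\in\Omega$. Let $o$ be the base point of the hyperbolic space $G/K$, and put $\mathsf d(z)=\operatorname{dist}(zo,o)$ for $z\in G$.

### 6.1. Matrices close to $K$

**Lemma 7.** *Let $Y\ge1$ and $0<h\ll1$. Consider the nonsingular $\gamma\in\mathrm M_2(\mathcal O)$ with $\mathsf d(g^{-1}\tilde\gamma g)\le h$.*

*(a) The number with $|\det\gamma|\le Y$ is $\ll Y^{5/2}+Y^4h^3$.*

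*(b) The number with $\det\gamma=m^2$ for some $m\in\mathcal O$, $|m|\le Y$, is $\ll Y^\varepsilon(Y^3+Y^6h^3)$.*

*Proof.* (a) The matrix $g^{-1}\gamma g$ has norm $\ll\sqrt Y$ and lies within $O(h\sqrt Y)$ of the five-dimensional real cone $\mathbb CK$. This region is covered by $O(Y^{5/2}(1+h\sqrt Y)^3)$ unit balls.

(b) A common divisor $t$ of the entries divides $m$, and the claimed bound for $Y/|t|$ is summable over $t$. So we may assume that $\gamma$ is primitive. Put $s=\gamma/m\in G$.

The $\mathcal O$-lattice $\{u\in\mathcal O^2:su\in\mathcal O^2\}$ has index $|m|^2$. By Minkowski's theorem, it contains $\mathbb C$-independent vectors $u,u'$ with $\|u\|\le\|u'\|$ and $\|u\|\|u'\|\ll Y$. Suppose that $\|u\|\asymp Z$ for a dyadic $Z\ll\sqrt Y$, and put $v=su$.

We first count the pairs $(u,v)$. Write $\|g^{-1}u\|^2=A|u_1+zu_2|^2+A^{-1}|u_2|^2$ with $A\asymp1$. The hypothesis gives
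$$\|g^{-1}u\|^2-\|g^{-1}v\|^2\ll hZ^2.\tag{6.1}$$
For $\zeta\in\mathbb C$, let $r_\zeta(j)$ be the number of $u_1\ll Z$ with $j\le|u_1+\zeta|^2<j+1$. If $u_1$ and $u_1+t$ are counted for the same $j$, then the integer $\Re(u_1\bar t)$ takes one of $O(1)$ values determined by $t$ and $\zeta$. For $t\ne0$ this leaves $\ll Z\gcd(\Re t,\Im t)/|t|$ choices for $u_1$. Hence $\sum_jr_\zeta(j)^2\ll Z^{2+\varepsilon}$ uniformly in $\zeta$. Fixing $u_2,v_2$ and applying Cauchy–Schwarz, we see that (6.1) has $\ll Z^{6+\varepsilon}(1+hZ^2)$ solutions.

Now fix $(u,v)$. The elements $s\in G$ with $su=v$ form a complex affine line. Those under consideration lie in a disc of radius $O(h)$, because $K$ acts simply transitively on $S^3$.

Let $s_1\ne s_2$ be two of them, with second vectors $u_1',u_2'$ of norm $\ll Y/Z$. The matrix $s_1^{-1}s_2$ is unipotent and fixes $u$, so $(1-s_1^{-1}s_2)u_2'$ is a nonzero multiple of $u$. Therefore
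$$\det\bigl(u_1',(1-s_1^{-1}s_2)u_2'\bigr)=\det(u_1',u_2')-\det(s_1u_1',s_2u_2')$$
is a nonzero Gaussian integer. This forces $\|s_1-s_2\|\gg Z^2/Y^2$, so there are $\ll1+h^2Y^4/Z^4$ choices for $s$. Altogether the count is
$$\ll Z^{6+\varepsilon}(1+hZ^2)(1+h^2Y^4/Z^4)\ll Y^{3+\varepsilon}(1+hY)^3.\qquad∎$$

### 6.2. The amplifier

Let $L=\ell^{1/6}$. Let $P$ contain one generator $l$ of each prime ideal with $L\le|l|^2\le2L$, so that $|P|\asymp L/\log L$. By (2.3), $|\lambda(l)|+|\lambda(l^2)|\ge1$. Choose $j\in\{1,2\}$ such that $|\lambda(l^j)|$ has mean at least $1/2$ on $P$, and put
$$B=\Bigl(\frac1{|P|}\sum_{l\in P}T_{l^j}\Bigr)^{2/j}.$$
Since $|\lambda(n)f|\le T_n|f|$ pointwise, we have
$$|f|\le4B|f|.\tag{6.2}$$

Write $B^\varkappa=\sum_nx_nT_n$ for an integer $1\le\varkappa\le6$. Let $\mu_\varkappa$ be the positive measure on $G$ that places mass $x_n/|n|$ at $g^{-1}\tilde\gamma g$ for each $n$ and each $\gamma\in\Gamma_n$. For bounded, compactly supported real functions on $G$, put $\mathcal P\Xi(x)=\sum_{\gamma\in\Gamma}\Xi(g^{-1}\gamma x)$. Unfolding gives
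$$\langle B^\varkappa\mathcal P\Xi,\mathcal P\Xi'\rangle=\iint\Xi(zy)\,\Xi'(y)\,dy\,d\mu_\varkappa(z).\tag{6.3}$$

**Lemma 8.** *For $0<h\ll1$, we have $\mu_\varkappa(\{\mathsf d\le h\})\preccurlyeq L^{-\varkappa/2}+L^\varkappa h^3$.*

*Proof.* Put $t=2\varkappa/j$. By (2.3), a product $T_{l_1^j}\cdots T_{l_t^j}$ is a sum of $O(1)$ operators $T_{m^j}$ with $m\mid l_1\cdots l_t$. Every prime that occurs exactly once among the $l_i$ divides $m$.

A given $m$ with $i$ prime factors therefore arises from $O(|P|^{(t-i)/2})$ tuples. Hence $x_{m^j}\preccurlyeq L^{-\varkappa/j}/|m|$, and $|m|\ll L^{\varkappa/j}$. By Lemma 7, the range $|m|\asymp Y$ contributes
$$\preccurlyeq L^{-\varkappa}(Y^{1/2}+Y^2h^3)\quad(j=1),\qquad\qquad\preccurlyeq L^{-\varkappa/2}(1+Y^3h^3)\quad(j=2).$$
Both bounds are acceptable. ∎

### 6.3. Amplification on subsets of $K$

**Lemma 9.** *If $E\subset K$ has measure $\kappa\ge\ell^{-1/6}$, then $\int_E|f(gk)|\,dk\preccurlyeq\kappa^{1/2}\ell^{1/3}$.*

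*Proof.* Let $\Xi(y)=\int_E1_{\mathcal U}(k^{-1}y)\,dk$. By (2.2), (6.2) and Cauchy–Schwarz,
$$\int_E|f(gk)|\,dk\preccurlyeq\delta^{-4}\langle|f|,\mathcal P\Xi\rangle+1\ll\delta^{-4}\|B^2\mathcal P\Xi\|_2+1.$$
By (6.3),
$$\|B^2\mathcal P\Xi\|_2^2=\int\!\!\iint_{E\times E}\operatorname{vol}(k\mathcal U\cap zk'\mathcal U)\,dk\,dk'\,d\mu_4(z).$$
The volume is $O(\delta^4)$, and it vanishes unless $k^{-1}zk'$ is bounded with off-diagonal entries $O(\delta)$. For given $z$ and $k$, this confines $k'$ to a set of measure $O(\delta^2)$. It also forces $\operatorname{dist}(zo,k\mathfrak l)\le C\delta$, where $C$ is a constant and $\mathfrak l$ is a fixed segment of the geodesic $\{a_ro:r>0\}$. Put
$$D_C(z)=\operatorname{meas}\{k\in E:\operatorname{dist}(zo,k\mathfrak l)\le C\delta\}.$$
Then $\|B^2\mathcal P\Xi\|_2^2\ll\delta^6\int D_C\,d\mu_4$, and it remains to show that
$$\int D_C\,d\mu_4\preccurlyeq\kappa\,\ell^{-1/3}.\tag{6.4}$$

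For each fixed $C$, the geometry of tubes through $o$ gives
$$D_C(z)\ll\min\bigl(\kappa,\delta^2\mathsf d(z)^{-2}\bigr),\qquad\int_{\mathsf d(z)\le h}D_C(z)\,dz\ll\kappa\delta^2h\quad(h\ge\delta).\tag{6.5}$$
Let $h_0=\ell^{-1/6}$. By Lemma 8, the region $\mathsf d\le2h_0$ contributes to (6.4)
$$\preccurlyeq\sum_{\substack{\delta\le h\ll h_0\\h\text{ dyadic}}}\min(\kappa,\delta^2h^{-2})\,(L^{-2}+L^4h^3)\preccurlyeq(\kappa+h_0)\ell^{-1/3}\ll\kappa\,\ell^{-1/3}.$$

For the remaining region, let $D$ be the restriction of $D_{C+1}$ to $\mathsf d\ge h_0$. By (6.5),
$$\|D\|_1\ll\kappa\delta^2,\qquad\|D\|_2^2\ll\kappa\delta^4/h_0.$$
Let $\xi\ge0$ be a bi-$K$-invariant bump function of integral $1$, supported in $\mathsf d\le\delta$, whose derivatives of order $i$ are $O_i(\delta^{-3-i})$. For $\mathsf d(z)>2h_0$ we have $D_C(z)\le\int D(zy)\xi(y)\,dy$. By (6.3), this region contributes at most $\langle B^4\mathcal PD,\mathcal P\xi\rangle$.

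We expand this inner product spectrally. The space $L^2(\Gamma\backslash G/K)$ consists of the constants, the cusp forms and the unitary Eisenstein series. The constants contribute $\ll L^4\|D\|_1$. The Laplace eigenvalues above $\ell^2$ contribute negligibly, by the smoothness of $\xi$. On the rest of the spectrum, $B$ has norm $\preccurlyeq1$. For cusp forms this follows from (2.5) and $|\lambda(l^j)|\le1+\lambda(l)^2$, and for Eisenstein series from the divisor bound. Thus
$$\langle B^4\mathcal PD,\mathcal P\xi\rangle\preccurlyeq L^4\kappa\delta^2+\|\mathcal PD\|_2\,\|B^3\mathcal P\xi\|_2.$$

Here $\|\mathcal PD\|_2\ll\|D\|_2$, as $D$ has bounded support. By (6.3) and Lemma 8,
$$\|B^3\mathcal P\xi\|_2^2\ll\delta^{-3}\mu_6(\{\mathsf d\le2\delta\})\preccurlyeq\delta^{-3}(L^{-3}+L^6\delta^3)\ll\delta^{-2}.$$
The region $\mathsf d>2h_0$ therefore contributes $\preccurlyeq\kappa\,\ell^{-1/3}+\kappa^{1/2}\ell^{-5/12}$. As $\kappa\ge\ell^{-1/6}$, this proves (6.4). ∎

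### 6.4. Completion of the proof

Let $f^*$ be the decreasing rearrangement of $k\mapsto|f(gk)|$ on $(0,1)$. The set where $|f(gk)|\ge f^*(\kappa)$ has measure at least $\kappa$, so it contains $\gg\kappa\ell$ points that are $\delta$-separated modulo $M$. Theorem 3 and Lemma 9 give
$$f^*(\kappa)^2\preccurlyeq\begin{cases}(\ell/\kappa)^{1/2}+\ell^{5/6},&\kappa<\ell^{-1/6},\\ \ell^{2/3}/\kappa,&\kappa\ge\ell^{-1/6}.\end{cases}$$
Integrating over $\kappa$, we obtain $\int_K|f(gk)|^2dk\preccurlyeq\ell^{2/3}$. By (1.2), $\Phi(g)^2\preccurlyeq\ell^{5/3}$, which is Theorem 1. ∎
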